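\documentclass[11pt]{article}
\usepackage{amssymb,amsthm,amsmath}
\usepackage{fullpage,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{question}{Question}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\T}{\mathbb{T}_d}
\newcommand{\1}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cA}{\mathcal{A}}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\dev}{dev}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\Var}{Var}

\title{{\bf Eigenvectors of random regular graphs:\\ The threshold for two nodal domains}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

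\begin{abstract}
Dekel, Lee and Linial observed numerically that many of the top eigenvectors of a random regular graph have only two nodal domains, and that the count begins to grow only further down the spectrum. We prove this and locate the transition. For every fixed $d\ge3$ there is an explicit constant $\kappa_d$ such that, in almost every $d$-regular graph on $n$ vertices, the $k$-th eigenvector has exactly two nodal domains for all $2\le k\le(\kappa_d-\eps)n/(\log\log n)^3$, and has $n^{1-o(1)}$ nodal domains for all $k\ge(\kappa_d+\eps)n/(\log\log n)^3$. We also find the doubly exponential law that governs the count beyond the threshold. Along the way we show that every eigenvector has Gaussian local moments up to order $c\log n/\log\log n$, and carries nearly its share of $\ell_2$ mass around every connected set of $\log n$ vertices.
\end{abstract}

\section{Introduction}

Let $G$ be a connected graph on $n$ vertices whose adjacency matrix $A$ has eigenvalues $\lambda_1\ge\dots\ge\lambda_n$. The signs of an eigenvector cut $G$ into connected pieces, its nodal domains. These pieces are the output of the simplest spectral partitioning algorithms, and their number is a standard statistic in quantum chaos. The discrete form of Courant's theorem \cite{DGLS} says that an eigenvector of $\lambda_k$ has at most $k$ weak nodal domains, in the following sense.

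\begin{definition}
Let $f:V(G)\to\R$. The {\em strong nodal domains} of $f$ are the connected components of $\{f>0\}$ and of $\{f<0\}$. The {\em weak nodal domains} are the maximal connected sets on which $f$ does not take both signs.
\end{definition}

If $f$ takes both signs, then it has at least two weak domains, and at least as many strong domains as weak ones.

Dekel, Lee and Linial \cite{DLL} asked how many nodal domains the eigenvectors of a random graph have. For $G(n,p)$ with $p$ fixed they proved that two domains cover all but boundedly many vertices. By the work of Arora and Bhaskara \cite{AB} and of Nguyen, Tao and Vu \cite{NTV}, the number of domains there is exactly two. For random $d$-regular graphs with $d$ fixed, the experiments in \cite{DLL} showed something different. The count stays at two for a long initial stretch of the spectrum, and then it rises.

\begin{question}\label{q:main}
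How many eigenvectors of a random $d$-regular graph have exactly two nodal domains, and how does the count grow after that?
\end{question}

Earlier work bears on the part of the spectrum where the count is large. Elon \cite{Elon1,Elon2} proposed that eigenvectors look locally like a Gaussian wave on the $d$-regular tree, and used this model to predict nodal counts. Backhausz and Szegedy \cite{BS} proved convergence to such a wave, with a variance that might vanish. Ganguly, McKenzie, Mohanty and Srivastava \cite{GMMS} showed that there are $n/\mathrm{polylog}(n)$ domains when $\lambda_k\le-2\sqrt{d-2}-\eps$. The variance is now known to be one for the extreme eigenvectors, by He, Huang and Yau \cite{HHY}, and in the bulk, by He, Huang and Wang \cite{HHW}. From the latter result one can deduce that there are linearly many domains at any fixed bulk energy. These limit theorems describe a typical vertex, so they cannot rule out a small domain somewhere in the graph. We know of no earlier proof that any eigenvector after the second has just two domains.

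We answer Question~\ref{q:main} for every degree. Logarithms are natural, and
\[
\kappa_d=\frac{2\pi^2\,d(d-1)\log^3(d-1)}{3(d-2)^2}.
\]

\begin{theorem}\label{thm:main}
For every $d\ge3$ and $\eps>0$ there are $\delta,c>0$ with the following property. If $G$ is a uniformly random $d$-regular graph on $n$ vertices, then asymptotically almost surely the following holds for every $k\ge2$ and every eigenvector $f$ of $\lambda_k$. Here $N(f)$ is the number of nodal domains, either weak or strong.
\begin{enumerate}
\item[(i)] If $k\le(\kappa_d-\eps)\,n/(\log\log n)^3$, then $N(f)=2$.
\item[(ii)] If $k\ge(\kappa_d+\eps)\,n/(\log\log n)^3$, then $N(f)\ge n^{1-o(1)}$. Moreover, in this range
\begin{equation}\label{eq:law}
n\exp\Big(-e^{(1+\eps)(\kappa_dn/k)^{1/3}}\Big)\le N(f)\le n\exp\Big(-e^{(1-\eps)(\kappa_dn/k)^{1/3}}\Big)
\end{equation}
when $k\le\delta n$, and $N(f)\ge cn$ when $k\ge\delta n$.
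\end{enumerate}
\end{theorem}

Part (i) requires control of every eigenvector around every vertex. This is provided by the next theorem. We call $f$ {\em normalized} if $\|f\|^2=n$, and write $\overline T$ for a vertex set $T$ together with its neighbors.

\begin{theorem}\label{thm:mass}
Fix $d\ge3$ and $\eps>0$. Asymptotically almost surely, every normalized eigenvector $f$ of $\lambda_2,\dots,\lambda_n$ satisfies $\|f\|_\infty^2\le(\log n)^{1+\eps}$ and
\[
\sum_{x\in\overline T}f(x)^2\ge(\log n)^{-\eps}\,|T|\qquad\text{for every connected set $T$ with $|T|\ge\log n$.}
\]
\end{theorem}

The lower bound is a form of no-gaps delocalization \cite{RV} for sets of logarithmic size.

\subsection{Overview of the proof}

Put $q=d-1$ and $\lambda_k=2\sqrt q\cos\theta$. In the tree, the radial eigenfunction decays like $q^{-r/2}$ and first changes sign near distance $\pi/\theta$. So an entry somewhat larger than $q^{\pi/2\theta}$ should force the opposite sign on an entire sphere around it, which creates a domain. A Gaussian entry is that large with probability roughly $\exp(-q^{\pi/\theta})$. This suggests \eqref{eq:law}, and a threshold where $q^{\pi/\theta}\approx\log n$.

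To detect events this rare, we show in Theorem~\ref{thm:gauss} that eigenvectors have Gaussian moments of almost logarithmic order. The proof uses the entropy method of \cite{BS} in the quantitative form of \cite{HHW}, where fourth moments on a star are treated in the bulk. The choice of noise and the expansion of the entropy at high noise are theirs. We need all orders at once, large subtrees, and energies up to the spectral edge.

For Theorem~\ref{thm:mass} we view $G$ as the result of inserting the set $T$ at random edges of a smaller random graph. This is a variant of the local resampling of \cite{BHY,HY}. The Gaussian moments describe the smaller graph at these edges well enough for a union bound over all connected sets of logarithmic size. As in \cite{DLL,RV}, the lower bound comes down to the smallest singular value of a tall random matrix.

Finally, we prove a Faber--Krahn type inequality. If a nonnegative function on a sparse set has Rayleigh quotient $2\sqrt q\cos\theta$, then its values must range over a factor of almost $q^{\pi/2\theta}$. Theorem~\ref{thm:mass} leaves room only for a factor of about $\sqrt{\log n}$. This excludes small domains up to the same threshold.

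\subsection{Preliminaries}

Throughout, $d\ge3$ is fixed, $n$ is large, and
\[
q=d-1,\qquad \ell=\log n,\qquad I=[-2\sqrt q,2\sqrt q].
\]
We work in the configuration model, a uniformly random matching of $dn$ half-edges. A graph is {\em $\varrho$-tangle-free} if it is simple and every ball of radius $\varrho\ell$ contains at most one cycle.

\begin{definition}
A statement holds {\em with overwhelming probability} if for every small $\varrho>0$ and every $M$, the probability that $G$ is $\varrho$-tangle-free and the statement fails is at most $n^{-M}$ for large $n$.
\end{definition}

Constants $c,C>0$ may change from line to line. They may depend on $d$, $\varrho$, $M$ and any other fixed parameters. The configuration model is simple with probability bounded away from zero, and given this it is asymptotically almost surely (a.a.s.) $\varrho$-tangle-free for small $\varrho$; see \cite{Wormald,HY}. Thus a statement that holds with overwhelming probability holds a.a.s.\ in the uniform model.

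\begin{fact}\label{fact}
\begin{enumerate}
\item[(a)] Fix $0<b\le\frac12$. With probability $1-n^{-\omega(1)}$, at most $n^b$ vertices have a cycle in their ball of radius $\frac b4\log_qn$.
\item[(b)] A.a.s., for all $\alpha\le c$, every set $S$ with $|S|\le\alpha n$ spans at most $(1+C/\log(1/\alpha))|S|$ edges.
\item[(c)] A $d$-regular graph has at most $n(ed)^t$ connected sets of size $t$. Every connected set $D$ with $|D|\ge t$ contains at least $|D|/(2dt)$ disjoint ones.
\end{enumerate}
\end{fact}

\begin{proof}
(a) Let $r$ be the radius and $j=\lceil n^{2b/3}\rceil$. The expected number of families of $j$ disjoint cycles of length at most $2r+1$ is at most $(Cq^{2r})^j/j!=n^{-\omega(1)}$. The vertices in question lie within distance $r$ of a maximal such family.

(b) Let $h$ be the least integer exceeding $(1+C/\log(n/j))j$. The expected number of $j$-sets spanning $h$ or more edges is at most $(en/j)^j2^{dj}(2j/n)^h$. This is at most $2^{-j}$, and is $o(1)$ for each fixed $j$.

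(c) The first claim is the usual count of subtrees. For the second, repeatedly cut from a rooted spanning tree a minimal branch with at least $t$ vertices. Such a branch has at most $dt$ vertices.
\end{proof}

A vertex is {\em tree-like} if its ball of radius $\frac18\log_qn$ is a tree. By (a), we may assume that all but $\sqrt n$ vertices are tree-like.

For $\im z>0$ let $R(z)=(A-z)^{-1}$ and $\Gamma(z)=\max\{1,\max_{x,y}|R_{xy}(z)|\}$. The identity $\im R=(\im z)RR^*$ gives $|R_{xy}'(z)|\le\Gamma(z)/\im z$. Hence, as in \cite{BKY},
\begin{equation}\label{eq:mono}
\Gamma(E+i\eta/t)\le t\,\Gamma(E+i\eta)\quad(t\ge1),\qquad \Gamma(z')\le C\,\Gamma(z)\quad(|z'-z|\le\tfrac12\im z).
\end{equation}

Let $\T$ be the $d$-regular tree, and let $\zeta=\zeta(z)$ solve $q\zeta+1/\zeta=z$ with $|\zeta|<q^{-1/2}$. The resolvent of $\T$ has entries $m_d\zeta^{\dist(x,y)}$, where $m_d=m_d(z)=1/(\zeta-1/\zeta)$. This is the Stieltjes transform of the Kesten--McKay law $\mu_d$, which has density $d\sqrt{4q-x^2}/(2\pi(d^2-x^2))$ on $I$. We have $|m_d|\le C$, and $\im m_d(\lambda+i\eta)\ge c\sqrt\eta$ for $\lambda\in I$ and $\eta\le1$. Differentiation shows that $\int\log(z-x)\,d\mu_d=-\log\zeta-\frac{d-2}2\log(1-\zeta^2)$. Therefore
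\begin{equation}\label{eq:U}
U(\lambda):=\int\log|x-\lambda|\,d\mu_d(x)=\frac q2\log q-\frac{d-2}4\log(d^2-\lambda^2)\qquad(\lambda\in I).
\end{equation}

For $\lambda=2\sqrt q\cos\theta$, the radial eigenfunction of $\T$ is
\begin{equation}\label{eq:phi}
\varphi_r=q^{-r/2}\Big(\cos r\theta+\frac{d-2}d\cot\theta\,\sin r\theta\Big),\qquad\text{so}\quad\varphi_1=\frac\lambda d,\quad\varphi_2=\frac{\lambda^2-d}{dq}.
\end{equation}
The {\em Gaussian wave} \cite{Elon2} is the centered Gaussian process $X$ on $\T$ with $\E X_uX_v=\varphi_{\dist(u,v)}$. It satisfies the eigenvalue equation. Root $\T$ at an edge, whose ends count as each other's parents. If $v$ has parent $p$, then for each child $u$ of $v$,
\begin{equation}\label{eq:innov}
X_u=(\lambda X_v-X_p)/q+\xi_u,
\end{equation}
where the {\em innovation} $\xi_u$ is $X_u$ minus the mean of $X$ over the children of $v$. By symmetry, $\xi_u$ is uncorrelated with $X$ at every vertex that is not a proper descendant of $v$. So the vectors of innovations at different vertices $v$ are i.i.d.\ and independent of the values on the root edge.

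Lastly, $\iota:\T\to G$ denotes a uniformly random covering map. It sends a given vertex to a uniform vertex of $G$, and is extended outwards by ordering the unused half-edges at random. We write $f_v=f(\iota v)$, and $\E_\iota$ for expectation over $\iota$ with $G$ fixed.

\section{Spectral properties of random regular graphs}

\subsection{The local law}

Our starting point is the following theorem of Huang and Yau.

\begin{theorem}[\cite{HY}]\label{thm:HY}
There is $c_*>0$ such that a.a.s.\ $\lambda_2,\dots,\lambda_n$ lie in the interval $I^+=\{E:|E|\le2\sqrt q+n^{-c_*}\}$. For some $C_0$, the following hold with overwhelming probability.
\begin{enumerate}
\item[(a)] For $k\ge2$ we have $|\lambda_k-\gamma_k|\le n^{-c}$, where $\gamma_k\in I$ is defined by $\mu_d([\gamma_k,\infty))=k/n$.
\item[(b)] Let $z=E+iK/n$ with $E\in I^+$ and $\ell^{C_0}\le K\le n$. Then $\Gamma(z)\le C$, and for every tree-like $x$ and every $y$ we have $|R_{xy}(z)-m_d\zeta^{\dist(x,y)}|\le K^{-c}$.
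\end{enumerate}
\end{theorem}

These are the theorems on extremal eigenvalues and rigidity in \cite[\S1.2]{HY}, and a weakened form of the local law \cite[Thm.~4.2]{HY}; see also \cite[\S2]{HMY}. Parts (a) and (b) are proved there with probability $1-O(n^{-M})$ among the tangle-free graphs that satisfy the conclusion of Fact~\ref{fact}(a).

\subsection{Eigenvectors have Gaussian moments}

\begin{theorem}[Gaussian moments]\label{thm:gauss}
Fix $a,B>0$. With overwhelming probability the following holds for every $\lambda\in I$ and every normalized $f$ with $\|f\|_\infty\le\ell^B$ and $\|(A-\lambda)f\|_\infty\le n^{-a}$. If $T\subset\T$ is a subtree with at most $\ell/\log\ell$ vertices, $t\in\R^T$ has $\|t\|_1\le1$, and $k\ge1$, then
\[
\Big|\E_\iota\Big(\sum_vt_vf_v\Big)^k-\E\Big(\sum_vt_vX_v\Big)^k\Big|\le n^{-c}\,k!\,\ell^{(B+1)k}.
\]
\end{theorem}

We need two lemmas. Let $\gamma$ be the law of the wave on a star, with center value $X_0$ and leaf values $X_1,\dots,X_d$. It is a nondegenerate Gaussian law on the hyperplane $\sum_{i\ge1}x_i=\lambda x_0$, uniformly in $\lambda\in I$. For a function $u(x_0,x_1)$ put $u^*(x_0,x_1)=u(x_1,x_0)$. The standard facts about Gaussian spaces used below can be found in \cite{Janson}.

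\begin{lemma}\label{lem:gap}
Let $w\in L^2(\gamma)$ be symmetric in the leaves and lie in the Wiener chaos of order $k\ge3$. Let $u=\E[w\mid X_0,X_1]$. Then, with constants depending only on $d$,
\[
\|w\|_2^2-\tfrac d2\|u\|_2^2\ge c\|w\|_2^2-C\|u-u^*\|_2^2 .
\]
\end{lemma}

The proof is in Appendix~\ref{app}. The second lemma counts colorings $\sigma:V\to\cA$, where $|\cA|^{d+1}\le n^{1/100}$. The {\em type} of $\sigma$ is the law $\mu$ of $\sigma\circ\iota$ on a star. Let $\nu$ be its marginal on an edge, which is symmetric. Put $\Phi(\mu)=H(\mu)-\frac d2H(\nu)$, where $H$ is Shannon entropy. The {\em Markov extension} of $\mu$ is the random coloring of $\T$ in which the root edge has law $\nu$, and the children of each vertex $v$ are drawn from $\mu$ given the colors of $v$ and its parent.

Fix a family of at most $e^{\sqrt n}$ {\em tests} $\Psi:\cA^T\to\mathbb C$, each with $|\Psi|\le1$ and with $T$ a subtree of size at most $\ell$. Let $\dev(\sigma)$ be the largest distance, over all tests, between $\E_\iota\Psi(\sigma\circ\iota)$ and the mean of $\Psi$ under the Markov extension of the type of $\sigma$.

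\begin{lemma}\label{lem:count}
Let $\Delta\ge0$. With probability at least $1-e^{-\sqrt n}$, for every $\mu$ the number of colorings of type $\mu$ with $\dev(\sigma)\ge\Delta$ is at most $\exp\big(n\Phi(\mu)-cn\Delta^2/\ell^2+n^{2/3}\big)$.
\end{lemma}

\begin{proof}
Before drawing the matching, give each vertex a color, and give each half-edge the color expected at its other end. At most $e^{nH(\mu)}$ such assignments have symmetrized empirical star law $\mu$, since each of them has probability $e^{-nH(\mu)}$ under $\mu^{\otimes n}$. Fix one. It has $n_{ab}=dn\,\nu(a,b)$ half-edges of kind $(a,b)$, and these must be matched to half-edges of kind $(b,a)$. The probability that this happens is
\[
\frac{\prod_{a<b}n_{ab}!\,\prod_a(n_{aa}-1)!!}{(dn-1)!!}\le\exp\Big(-\frac{dn}2H(\nu)+C|\cA|^2\ell\Big).
\]
Given this event, the matching is a product of uniform matchings.

Now reveal $\iota$ along $T$. The Markov extension is the same exploration with partners drawn with replacement. At a half-edge of kind $(a,b)$ the two explorations separate with probability at most $|T|/(n\nu(a,b))$, and in the Markov extension this kind has probability $\nu(a,b)$. So the conditional mean of $\E_\iota\Psi$ is within $2\ell^2|\cA|^2/n\le n^{-1/2}$ of the Markov mean.

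Switching two edges changes $\E_\iota\Psi$ by $O(\ell/n)$. By Azuma's inequality for random matchings \cite{Wormald}, a deviation of $\Delta$ has conditional probability at most $C\exp(-cn\Delta^2/\ell^2)$. Sum over the tests, and apply Markov's inequality to each of the at most $(n+1)^{|\cA|^{d+1}}$ types.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:gauss}]
Put $s=\ell^{-B-1}$, $\eta=n^{-b}$ and $\tau=\eta^2$. Here $b>0$ is so small that $n^{-a}$, $n^{-1/10}$ and the errors in Theorem~\ref{thm:HY} for $K=n\eta$ are below $\eta^{10}$, and that $\cA=\tau\mathbb Z\cap[-1/\tau,1/\tau]$ satisfies $|\cA|^{d+1}\le n^{1/100}$. As tests we take the functions $\exp(i\sum t_v\sigma_v)$, with $t$ in a grid of mesh $1/n$. Fix a graph that satisfies Theorem~\ref{thm:HY}(a,b), and Lemma~\ref{lem:count} for both $\Delta=0$ and $\Delta=\eta^{1/10}$. From now on the randomness is auxiliary, and $h$ denotes differential entropy.

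\medskip\noindent{\em Step 1: Adding noise.}
Let $z=\lambda+i\eta$ and $\omega^2=(1-s^2)\eta/\im m_d(z)$, so that $c\eta\le\omega^2\le C\sqrt\eta$. Let $Y=sf+Z$, where $Z$ is a centered Gaussian vector in $\R^V$ with covariance
\[
\Lambda=\omega^2\big((A-\lambda)^2+\eta^2\big)^{-1}=(1-s^2)\,\frac{\im R(z)}{\im m_d(z)}.
\]
The eigenvalues of $\Lambda$ lie in $[c\eta,C\eta^{-3/2}]$, and $\E\|(A-\lambda)Z\|^2\le n\omega^2$. The sequence $\im(m_d\zeta^r)/\im m_d$ starts at $1$ and satisfies the recursion of $\varphi_r$ up to errors $O(\eta/\im m_d)$. The characteristic roots of that recursion have modulus $q^{-1/2}<1$, so the errors do not accumulate. By Theorem~\ref{thm:HY}, for tree-like $x$,
\begin{equation}\label{eq:noise}
\Lambda_{xy}=(1-s^2)\varphi_{\dist(x,y)}+O(\sqrt\eta),\qquad \frac{h(Y)}n=\frac12\log(2\pi e\omega^2)-U(\lambda)+O(\eta).
\end{equation}

\medskip\noindent{\em Step 2: An idealized star.}
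For $y\in\R^{d+1}$ let $\res y=\sum_{i\ge1}y_i-\lambda y_0$. Let $\Pi y$ be the point of the hyperplane obtained by subtracting $(\res y)/d$ from each leaf. We use $x_0,\dots,x_{d-1}$ as coordinates on the hyperplane, so that $y\mapsto(\Pi y,\res y)$ has Jacobian one. The covariance of $\gamma$ has determinant $((1-\varphi_1^2)d/q)^q/d$, and that of its edge marginal $\gamma_e$ has determinant $1-\varphi_1^2$. Comparing with \eqref{eq:U} gives
\begin{equation}\label{eq:bethe}
h(\gamma)-\tfrac d2h(\gamma_e)=-U(\lambda).
\end{equation}

Let $F$ be $f\circ\iota$ on a star. Let $S^\circ=s\Pi F+\sqrt{1-s^2}\,X$, with $X\sim\gamma$ independent. Write $1+w$ for the density of $S^\circ$ with respect to $\gamma$, and $1+u$ for the density of its edge marginal $S^\circ_e$ with respect to $\gamma_e$. By Mehler's formula, $w=w^{(s)}=\sum_{k\ge1}s^kw_k$, where $w_k$ lies in the $k$-th chaos and does not depend on $s$. Since $s|F|=O(1/\ell)$, the same formula gives $\|w^{(8s)}\|_2=o(1)$. Hypercontractivity and H\"older's inequality now give
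\[
\|u\|_3\le\|w\|_3\le\|w^{(\sqrt2s)}\|_2\le\|w\|_2^{5/6}\|w^{(8s)}\|_2^{1/6}\le\|w\|_2^{5/6}.
\]
So $\Ent w:=\E_\gamma(1+w)\log(1+w)$ equals $\frac12\|w\|_2^2+o(\|w\|_2^2)$, and $\Ent u=\frac12\|u\|_2^2+o(\|w\|_2^2)$.

We have $|\Pi F-F|=O(n^{-a})$, and the law of $F$ on an edge is symmetric. Hence $\|u-u^*\|_2=O(n^{-a})$. By the approximate eigenvalue equation, the first two moments of $\Pi F$ agree with those of $\gamma$ up to $O(\eta)$, so $\|w_1\|_2,\|w_2\|_2=O(\eta)$. Applying Lemma~\ref{lem:gap} in each higher chaos, we get $\Ent w-\frac d2\Ent u\ge c\|w\|_2^2-O(\eta)$. The agreement of second moments also gives $h(S^\circ)=h(\gamma)-\Ent w+O(\eta)$, and likewise on the edge. Thus
\begin{equation}\label{eq:ideal}
h(S^\circ)-\tfrac d2h(S^\circ_e)\le-U(\lambda)-c\|w\|_2^2+O(\eta).
\end{equation}

\medskip\noindent{\em Step 3: The mean type.}
Let $\sigma(x)$ be the point of $\cA$ nearest to $Y_x$. Let $\mu_\sigma$ be the type of $\sigma$, and let $\bar\mu=\E\mu_\sigma$, with edge marginal $\bar\nu$. To {\em dither} a color is to add an independent uniform variable on $[-\tau/2,\tau/2]$. Let $S$ be a dithered sample from $\bar\mu$. Let $p^\circ$ be the Lebesgue density of $S^\circ$, and let $p$ be the density on $\R^{d+1}$ under which $\Pi y\sim p^\circ$ and $\res y\sim N(0,\omega^2)$ are independent. If $\mathcal D\ge0$ is the relative entropy of $S$ with respect to $p$, then
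\[
H(\bar\mu)=-\E\log p(S)-\mathcal D+(d+1)\log(1/\tau).
\]
By \eqref{eq:noise}, $\Pi S$ and $S^\circ$ can be coupled at $L^2$ distance $O(\eta^{1/4})$. Since $p^\circ$ is a mixture of Gaussians with a common covariance and bounded means, $|\nabla\log p^\circ(x)|\le C(1+|x|)$. Also $\E(\res S)^2\le(1+O(\eta))\omega^2$. It follows that
\[
-\E\log p(S)\le h(S^\circ)+\tfrac12\log(2\pi e\omega^2)+O(\eta^{1/4}).
\]

On an edge, $Y\circ\iota$ is within $O(\sqrt\eta)$ of $S_e^\circ$ in total variation. So the entropies of their roundings differ by $O(\sqrt\eta\,\ell)$. The uniform law maximizes entropy on each cell, and the mass outside $[-1/\tau,1/\tau]^2$ is negligible. Hence $H(\bar\nu)\ge h(S_e^\circ)+2\log(1/\tau)-O(\eta^{1/4})$. Together with \eqref{eq:noise} and \eqref{eq:ideal}, these bounds give
\begin{equation}\label{eq:Phi}
\Phi(\bar\mu)\le h(Y)/n+\log(1/\tau)-\mathcal D-c\|w\|_2^2+C\eta^{1/4}.
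\end{equation}

\medskip\noindent{\em Step 4: Counting.}
The correlation of two functions of jointly Gaussian vectors is at most the largest canonical correlation of those vectors (Gebelein's inequality). For the restrictions of $Y$ to two stars, this is at most $C/\eta$ times the largest entry of $|\Lambda_{xy}|$ between them. The average of $|\Lambda_{xy}|$ is at most $\|\Lambda\|/\sqrt n$. So each atom of $\mu_\sigma$ has variance $O(\eta^{-5/2}n^{-1/2})$.

Let $\mathcal E$ be the event that $\mu_\sigma$ is within $n^{-1/10}$ of $\bar\mu$ in total variation, that $\|Y\|_\infty\le1/(2\tau)$, and that the density of $Y$, evaluated at $Y$, is at most $\exp(-h(Y)+n^{2/3})$. The last condition is a $\chi^2$ tail bound, so $\Pr(\mathcal E)\ge1-n^{-c}$. Each coloring occurs together with $\mathcal E$ with probability at most $\tau^n\exp(-h(Y)+n^{2/3})$. On $\mathcal E$ we have $\Phi(\mu_\sigma)\le\Phi(\bar\mu)+\eta$. Lemma~\ref{lem:count} and \eqref{eq:Phi} therefore give
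\[
\Pr\big(\mathcal E,\ \dev(\sigma)\ge\Delta\big)\le\exp\Big(-n\big(\mathcal D+c\|w\|_2^2+c\Delta^2/\ell^2-C\eta^{1/4}\big)\Big).
\]
Taking $\Delta=0$ shows that $\mathcal D+\|w\|_2^2=O(\eta^{1/4})$. Taking $\Delta=\eta^{1/10}$ shows that $\dev(\sigma)\le\eta^{1/10}$ with probability $1-n^{-c}$.

\medskip\noindent{\em Step 5: From stars to subtrees.}
Let $\hat\gamma$ be the law under which $\Pi y\sim\gamma$ and $\res y\sim N(0,\omega^2)$ are independent. By Pinsker's inequality, on $\mathcal E$ the dithered $\mu_\sigma$ is within $O(\eta^{1/8})$ of $\hat\gamma$ in total variation. Under $\hat\gamma$, the innovations of $y_2,\dots,y_d$ are independent of $(y_0,y_1)$ and have the same law as in the wave.

Generate the dithered Markov extension of $\mu_\sigma$ along $T$, one star at a time. Every star has the dithered law $\mu_\sigma$. So at each step the conditional law of the innovations is, on average, within $O(\eta^{1/8})$ of their law in the wave. We can therefore couple this process with $X$ so that, outside an event of probability $O(\ell\eta^{1/8})$, all innovations agree, the root edges differ by $O(\omega\ell)$, and $|\res|\le\omega\ell$ on every star used. Both processes then obey the stable recursion \eqref{eq:innov} up to $O(\omega\ell)$, so they differ by $O(\omega\ell)$ on $T$. Combining this with the bound on $\dev(\sigma)$, and writing $v_t=\Var\sum t_vX_v$, we get
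\[
\E\,\E_\iota\exp\Big(i\sum t_vY_{\iota v}\Big)=e^{-v_t/2}+O(n^{-c})\qquad(\|t\|_1\le1).
\]

\medskip\noindent{\em Step 6: Removing the noise.}
By \eqref{eq:noise}, the left side equals $e^{-(1-s^2)v_t/2}\,\E_\iota\exp(is\sum t_vf_v)+O(n^{-c})$. So the entire function
\[
\chi(x)=\E_\iota\exp\Big(ixs\sum t_vf_v\Big)-e^{-x^2s^2v_t/2}
\]
is $O(n^{-c})$ on $[-1,1]$. It is $O(1)$ on the disc $|x|\le2$, because $s\|f\|_\infty\le1$. By the two-constants theorem it is $O(n^{-c})$ on the unit disc, with a smaller $c$. Cauchy's estimate for its Taylor coefficients finishes the proof.
\end{proof}

Theorem~\ref{thm:HY}(b) shows that $\sum f_j(x)^2\le\ell^{O(1)}$, where the sum runs over orthogonal normalized eigenvectors $f_j$ with eigenvalues within $\ell^{O(1)}/n$ of some $E\in I^+$. So there are $\ell^{O(1)}$ such eigenvectors, and Theorem~\ref{thm:gauss} applies to every normalized vector in their span, with $\lambda$ the point of $I$ nearest to $E$. Mixed moments follow from the identity
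\[
x_1\cdots x_k=\frac1{2^kk!}\sum_{e\in\{\pm1\}^k}e_1\cdots e_k\Big(\sum_ie_ix_i\Big)^k .
\]
In degree $k\le\ell$ the error is at most $n^{-c}\ell^{O(k)}$. We fix an even integer $p_0\sim c\,\ell/\log\ell$, with $c$ small enough for the finitely many uses below, and record the conclusion.

\begin{corollary}\label{cor:poly}
With overwhelming probability the following holds for every polynomial of degree at most $2p\le2p_0$ whose coefficients have absolute sum $\ell^{O(p)}$. Its mean changes by at most $\ell^{-100p_0}$ under either of these replacements.
\begin{enumerate}
\item[(a)] Replace $(f_v)_{v\in T}$ by $(X_v)_{v\in T}$. Here $f$ is a normalized vector in a span as above, and $T$ is as in Theorem~\ref{thm:gauss}.
\item[(b)] Replace the variables $f_j(a_i)+\beta f_j(b_i)$ by independent centered Gaussians of variance $1+\beta^2+2\beta\lambda/d$. Here the $f_j$ are as above, $\beta\in\{0,1,-1\}$ is fixed, and the $(a_i,b_i)$ are independent uniform directed edges.
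\end{enumerate}
\end{corollary}

\subsection{The resolvent at the logarithmic scale}

Our next goal is to bound $\Gamma(E+iK/n)$ for $K$ as small as $\ell$. Choose $K_1=\ell^{C_1}\ge\ell^{C_0}$ so that the error in Theorem~\ref{thm:HY}(b) at $z_1=E+iK_1/n$ is below $\ell^{-10}$. Let $K_2=\ell^{10}K_1$ and $W=\{j:|\lambda_j-E|\le K_2/n\}$. If $z=E+iK/n$ with $K\le2K_1$, and $j\notin W$, then
\begin{equation}\label{eq:far}
\Big|\frac1{\lambda_j-z}-\frac1{\lambda_j-z_1}\Big|+\im\frac1{\lambda_j-z}\le C\ell^{-10}\im\frac1{\lambda_j-E-iK_2/n}.
\end{equation}
By Cauchy--Schwarz and Theorem~\ref{thm:HY}(b), the indices outside $W$ thus contribute $O(\ell^{-10})$ to each entry of $R(z)-R(z_1)$ and of $\im R(z)$.

\begin{lemma}[Typical entries]\label{lem:typical}
Fix $\delta>0$. With overwhelming probability the following holds for all $E\in I^+$, all $1\le K\le K_1$, all even $p\le p_0$ and every vertex $y$. Let $z=E+iK/n$, and let $(a,b)$ be a uniform directed edge. Then each of $R_{aa}-\E R_{aa}$, $R_{ab}-\E R_{ab}$ and $R_{ay}$ has modulus at most
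\[
C\ell^\delta\Big(\sqrt{p\,\Gamma(z)/K}+p/K\Big)+1/\ell,
\]
except with probability $\ell^{-\delta p}+n^{-1/3}$ over the choice of $(a,b)$.
\end{lemma}

\begin{proof}
By \eqref{eq:far}, $R_{xy}(z)=R_{xy}(z_1)+\sum_{j\in W}c_jf_j(x)f_j(y)+O(\ell^{-10})$, where $|c_j|\le2/(n|\lambda_j-z|)$. Thus $|c_j|\le2/K$, and both $\sum|c_j|^2$ and $\sum|c_j|^2f_j(y)^2$ are at most $4\Gamma/K$. Except with probability $n^{-1/3}$, the vertex $a$ is tree-like and at distance at least $\frac18\log_qn$ from $y$. Then $R(z_1)$ contributes $O(\ell^{-10})$ to each of the three variables.

For $R_{ay}$, the sum over $W$ is a linear form in the $f_j(a)$. For $R_{aa}$ it is a diagonal quadratic form in them. For $R_{ab}$ it is a difference of two such forms, in the variables $f_j(a)\pm f_j(b)$. In Gaussian variables, the centered forms have $L^p$ norm $O(\sqrt{p\Gamma/K}+p/K)$ by Bernstein's inequality. Apply Corollary~\ref{cor:poly}(b) and Markov's inequality.
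\end{proof}

We now describe insertion. A {\em pattern} is a set $T$ of $t$ new vertices, with $t$ even, in which some half-edges are matched to form a connected simple graph with at most one cycle. It has $2m$ free half-edges, where $\max(t,4)\le2m\le dt$. To {\em insert} it into $G$, choose $m$ distinct random edges $(a_i,b_i)$ with random directions. Delete them, and attach their $2m$ ends to the free half-edges according to some bijection. Call the result $\widetilde G$.

For each fixed bijection this operation is reversible. So if $G$ comes from the configuration model, then so does $\widetilde G$, conditioned on inducing the pattern on $T$. Unless stated otherwise, the bijection is uniformly random. When bounding probabilities we may treat the chosen edges as independent, at the cost of a factor of two. Let $a_i',b_i'\in T$ be the new neighbors of $a_i,b_i$. For any function $f$ on $\widetilde G$ we have, on the old vertices,
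\begin{equation}\label{eq:source}
Af=\widetilde Af+u,\qquad u=\sum_i\big(f(b_i)-f(a_i')\big)\delta_{a_i}+\big(f(a_i)-f(b_i')\big)\delta_{b_i}.
\end{equation}
The graphs we compare differ in size by $O(\ell)$. By \eqref{eq:mono}, we may use the same $z$ for all of them.

\begin{lemma}\label{lem:insert}
Let $t\le\varrho\ell/10$ be even, and let $\mathcal P$ be an isomorphism-invariant property of a graph together with a vertex set. The probability that the $n$-vertex random graph is $\varrho$-tangle-free and has a connected set of size $t$ with property $\mathcal P$ is at most
\[
2n(ed)^t\max_{\mathrm{patterns}}\Pr\big[\,G\text{ is $(\varrho/10)$-tangle-free and $(\widetilde G,T)$ has }\mathcal P\,\big],
\]
where $G$ has $n-t$ vertices.
\end{lemma}

\begin{proof}
Sum over the set and the pattern it induces, and use Fact~\ref{fact}(c). It remains to show that, given a $\varrho$-tangle-free $\widetilde G$, the graph $G$ is $(\varrho/10)$-tangle-free with probability at least $\frac12$. Now $G$ is obtained by deleting $T$ and pairing the $2m$ loose ends uniformly. The subgraph $B$ induced within distance $\varrho\ell/2$ of $T$ has at most one cycle. So each component of $B-T$ has one loose end, except for at most one component, which has two. With probability at least $\frac23$ these two are not paired with each other. Then the new edges create no cycle in $B-T$. Every ball of radius $\varrho\ell/10$ in $G$ either lies within the vertices of $B-T$, or contains no new edge. In both cases it has at most one cycle.
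\end{proof}

Let $g_\pm=g_\pm(z)$ be the mean of $R_{aa}\pm R_{ab}$ over directed edges. Thus $g_\pm=\frac1n\tr[(1\pm A/d)R]$, and $\im g_\pm\ge0$.

\begin{lemma}\label{lem:mean}
Let $K\in[\ell^{0.9},K_1]$ be a fixed power of $\ell$. Suppose that, with overwhelming probability, $\Gamma(E+iK/n)\le C\ell^{0.01}$ for all $E\in I^+$. Then, with overwhelming probability, $g_\pm=m_d(1\pm\zeta)+o(1)$ uniformly at these points.
\end{lemma}

\begin{proof}
By a union bound over a grid of mesh $n^{-10}$, we may fix $z$. Fix a sign as well, write $g=g_\pm$, and let
\[
Q(g)=(d\mp z)g^2+(z\mp2)g+1 .
\]
One root of $Q$ is $g_0=m_d(1\pm\zeta)$, and $\im g_0\ge0$. The discriminant is $z^2-4q$, so the other root is $\overline{g_0}+o(1)$. Since $|g-\overline{g_0}|\ge|g-g_0|$, it suffices to prove that $|Q(g)|\le\ell^{-0.1}$.

Fix the radius $r=\varrho\ell$. Call a graph {\em good} if it is simple, its balls of radius $r$ have at most one cycle, and it satisfies Fact~\ref{fact}(a) with $b=\frac12$, the assumed bound on $\Gamma$, and Lemma~\ref{lem:typical} with $\delta=0.01$. Call an edge $(a,b)$ {\em typical} if $R_{aa}$, $R_{bb}$ and $R_{ab}$ are within $\ell^{-0.15}$ of their means. Taking $p\sim\sqrt\ell$, we see that in a good graph the fraction of atypical edges is at most $e^{-\sqrt\ell}$.

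Insert a single edge $xy$ into a good graph, joining $x$ to $a_1,\dots,a_q$ and $y$ to $b_1,\dots,b_q$. With probability at least $\frac12$, the chosen edges are typical, the entries of $R$ between different ones are at most $\ell^{-0.15}$, and their neighborhoods of radius $3r$ are disjoint trees. Assume this. Then $\widetilde G$ is simple, and its balls of radius $r$ still have at most one cycle. By interlacing, $\tr R$ changes by $O(n/K)$. As $AR=1+zR$, this gives $\widetilde g=g+O(1/K)$, and so $|Q(\widetilde g)-Q(g)|\le\ell^{-0.8}$.

Suppose in addition that $\widetilde G$ is good and that $xy$ is typical in it. Let $f=\widetilde R(\delta_x\pm\delta_y)$, and put
\[
\alpha=f(x)\pm f(y)=2g+O(\ell^{-0.15}),\qquad\beta=\sum_i\big(f(a_i)\pm f(b_i)\big).
\]
The equations at $x$ and $y$ give $\beta=2+(z\mp1)\alpha$. On the old vertices $f=Ru$ by \eqref{eq:source}, which gives $\beta=g(\pm\beta-q\alpha)+O(\ell^{-0.14})$. Eliminating $\alpha$ and $\beta$, we get $Q(g)=O(\ell^{-0.13})$.

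For $j\le\ell^{0.6}+1$, let $P_j$ be the probability that the random graph on $n+2j$ vertices is good and has $|Q(g)|\ge\ell^{-0.1}-j\ell^{-0.8}$. If $G$ is such a graph, then with probability at least $\frac12$ the graph $\widetilde G$ is either tangle-free but not good, or is counted by $P_{j+1}$ and has $xy$ atypical. Up to relabeling and conditioning on an event of probability $1-o(1)$, $xy$ is a uniform edge of a random graph. Hence
\[
\tfrac12P_j\le2n^{-M}+2e^{-\sqrt\ell}P_{j+1}.
\]
Iterating $\lceil\ell^{0.6}\rceil$ times gives $P_0\le5n^{-M}$.
\end{proof}

\begin{theorem}\label{thm:Gamma}
For every $\eps>0$, with overwhelming probability, $\Gamma(E+iK/n)\le\ell^\eps$ for all $E\in I^+$ and $\ell\le K\le n$.
\end{theorem}

\begin{proof}
Let $\delta=\min(\eps/2,0.01)$. By \eqref{eq:mono} and Theorem~\ref{thm:HY}, it suffices to prove $\Gamma\le C$ at the finitely many scales $K=\ell^{1+\delta+j\delta/2}<\ell^{C_0}$, $j\ge0$. We use downward induction on $j$, and may again fix $E$.

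The induction hypothesis and \eqref{eq:mono} give $\Gamma\le C\ell^{\delta/2}$ at scale $K$. Apply Lemma~\ref{lem:mean}, and Lemma~\ref{lem:typical} with exponent $\delta/8$ and $p=p_0$. For a suitable $\eps_n\to0$ and each $y$, a random edge $(a,b)$ then satisfies, with probability $1-n^{-c}$,
\begin{equation}\label{eq:goodedge}
|R_{aa}-m_d|,\ |R_{bb}-m_d|,\ |R_{ab}-m_d\zeta|,\ |R_{ay}|,\ |R_{by}|\le\eps_n .
\end{equation}

Insert a pattern $T$ of bounded size into a graph with this property, and fix a vertex $y$ of $\widetilde G$. If $y\in T$, we omit all terms of $R$ that involve $y$. Call a chosen edge {\em bad} if it violates \eqref{eq:goodedge}, or if an entry of $R$ between it and another chosen edge exceeds $\eps_n$. Reveal the edges in order. Each one is bad on account of \eqref{eq:goodedge} or of an earlier edge with conditional probability $O(n^{-c})$. The same holds in the reverse order. So there is a constant $J$, {\em independent of the pattern}, such that with probability $1-n^{-M-3}$ at most $J$ edges are bad.

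Let $f=\widetilde R\delta_y$. For a directed edge of $\widetilde G$ put $\xi(p,v)=f(v)-\zeta f(p)$. On the old vertices $f=Ru+R\delta_y$, and $\|u\|_1=O(\widetilde\Gamma)$. If $(a,b)$ is a chosen edge that is not bad, then since $m_d(1-\zeta^2)=-\zeta$,
\[
f(a)-\zeta f(b)=-\zeta\big(f(b)-f(a')\big)+o(\widetilde\Gamma).
\]
That is, $\xi(a',a)=o(\widetilde\Gamma)$, and similarly $\xi(b',b)=o(\widetilde\Gamma)$. By Lemma~\ref{lem:insert}, the following therefore holds in the random graph with overwhelming probability. For every $y$ and every connected set $T$ of bounded even size, $f=R\delta_y$ has $\xi=o(\Gamma)$ on all but $2J$ of the edges leaving $T$. On the remaining edges $|\xi|\le2\Gamma$.

The equation $(A-z)f=\delta_y$ can be written in the two forms
\[
(1/\zeta-\zeta)f(x)=\sum_{v\sim x}\xi(x,v)-\delta_{xy},\qquad
\xi(p,v)=\zeta\sum_{v'\sim v,\ v'\ne p}\xi(v,v')-\zeta\delta_{vy}.
\]
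Given $x$, let $T$ be the ball of a constant radius $r$ around $x$, with one more vertex if parity requires it. Expand $f(x)$ along non-backtracking walks until they leave $T$. As $T$ has at most one cycle, there are $O(1)$ such walks of each length between two given vertices. Since $|\zeta|\le q^{-1/2}$, the expansion converges and gives
\[
|R_{xy}|\le C+\big(CJq^{-r/2}+o(1)\big)\Gamma,
\]
where $C$ does not depend on $r$. Choose $r$ with $CJq^{-r/2}\le\frac13$ and maximize over $x$ and $y$. This gives $\Gamma\le2C$.
\end{proof}

\section{Nodal domains}

\subsection{Eigenvectors are not too small on connected sets}

\begin{proof}[Proof of Theorem~\ref{thm:mass}]
A normalized eigenvector of $\lambda$ satisfies $f(x)^2\le\ell\,\im R_{xx}(\lambda+i\ell/n)$. So the first claim follows from Theorem~\ref{thm:Gamma}.

For the second, fix an even $t$ with $\varrho\ell/20\le t\le\varrho\ell/10$. It suffices to treat connected sets of size $t$. Indeed, Fact~\ref{fact}(c) packs a larger set with disjoint sets $T$ of this size, each vertex lies in at most $d+1$ of the sets $\overline T$, and $\eps$ is arbitrary. The factor $n(ed)^t$ in Lemma~\ref{lem:insert} is polynomial in $n$. So we may fix a pattern $T$, and a point $E$ of a grid of mesh $n^{-10}$ in $I^+$. We must exclude, with probability $1-O(n^{-M})$, a normalized eigenvector $f$ of $\widetilde G$ with
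\begin{equation}\label{eq:light}
|\lambda-E|\le n^{-10},\qquad\sum_{x\in\overline T}f(x)^2\le\ell^{-\eps}t .
\end{equation}

Let $\delta=\min(\eps/10,0.001)$ and $K=\ell^{1-\delta}$. We fix a graph $G$ that satisfies the results of Section~2. By Theorem~\ref{thm:Gamma} and \eqref{eq:mono}, $\Gamma\le\ell^{2\delta}$ at all scales from $K$ to $n$. Let $\mathcal W$ be the span of the eigenvectors of $G$ with eigenvalues within $K/n$ of $E$. Lemma~\ref{lem:mean} bounds $\frac1n\im\tr R(E+iK/n)$, so $\dim\mathcal W\le CK$. Let $R^\perp$ equal $(A-E)^{-1}$ on $\mathcal W^\perp$ and zero on $\mathcal W$. Let $S$ be the list of the $2m$ ends of the chosen edges, and note that $m\asymp\ell$. We claim that with probability $1-O(n^{-M})$:
\begin{enumerate}
\item[(1)] $\|\im R(E+iK'/n)|_{S\times S}\|\le C\ell^{3\delta}$ for each $K'=2^jK\le2K_1$, $j\ge0$;
\item[(2)] $\|R^\perp|_{S\times S}\|\le\ell^{4\delta}$;
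\item[(3)] $\|h|_S\|^2\ge cm$ for every normalized $h\in\mathcal W$.
\end{enumerate}

For (1), put $\beta_j=\frac1n\im(\lambda_j-E-iK'/n)^{-1}$. By \eqref{eq:far}, the matrix is within $o(1)$ of the Gram matrix of the vectors $\phi_x=(\sqrt{\beta_j}f_j(x))_{j\in W}$, $x\in S$. So it suffices to bound $\|\sum_i\phi_{a_i}\phi_{a_i}^\top\|$, the $b_i$ being treated in the same way. We have $\beta_j\le1/K$, $\sum\beta_j\le\ell^{2\delta}$ and $\|\phi_x\|^2\le\ell^{2\delta}$. If the $f_j(a_i)$ were independent standard Gaussians, the usual bound for Gaussian matrices would bound this norm in $L^{p_0}$ by
\[
C\Big(\sum_j\beta_j+(m+p_0)\max_j\beta_j\Big)\le C\ell^{2\delta}.
\]
Apply Corollary~\ref{cor:poly}(b) to the trace of the $p_0$-th power. It shows that the norm exceeds $\ell^{3\delta}$ with probability at most $n^{-c}$. To improve the probability, split the terms into consecutive blocks, closing a block as soon as its sum has norm above $\ell^{3\delta}$. Every block has norm at most $2\ell^{3\delta}$, and $J$ blocks are closed with probability at most $n^{-cJ}$. A large constant $J$ gives (1).

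For (2), write $R^\perp-R(z_1)=\psi(A)$. Then $|\psi(x)|\le C\sum_{K'}\im(x-E-iK'/n)^{-1}$ for all real $x$, where the sum runs over the $O(\log\ell)$ scales in (1). So $\|\psi(A)|_{S\times S}\|\le C\ell^{3\delta}\log\ell$. Reveal the edges in both orders, as in the proof of Theorem~\ref{thm:Gamma}. With the required probability, all but $O(1)$ of them have tree-like ends and lie at distance at least $\frac18\log_qn$ from all the others. Then $\|R(z_1)|_{S\times S}\|\le C$ by Theorem~\ref{thm:HY}(b), and (2) follows.

For (3), fix a normalized $h\in\mathcal W$ and a small constant $\beta$. By Theorem~\ref{thm:gauss} and the method of moments, $\Pr(|h(a_i)|\le\beta)\le\beta$. So the probability that this happens for half of the indices $i$ is at most $2^m\beta^{m/2}\le n^{-M-1}$. All $h\in\mathcal W$ satisfy $\|h\|_\infty\le\ell\|h\|/\sqrt n$. A net of relative mesh $\ell^{-2}$ therefore suffices, and it has $(3\ell^2)^{CK}=n^{o(1)}$ points. This proves (3).

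Now suppose that $f$ satisfies \eqref{eq:light}, and restrict it to the old vertices. Let $h$ be its projection on $\mathcal W$. By \eqref{eq:source}, $f=h+R^\perp u$ up to an error of norm $o(1)$. Here $u$ is supported on $S$ and $\|u\|^2\le C\ell^{1-\eps}$. With $z=E+iK/n$, claim (1) gives
\[
\|R^\perp u\|^2\le2\|R(z)u\|^2=\frac{2n}K\langle u,\im R(z)u\rangle\le Cn\ell^{4\delta-\eps}=o(n).
\]
So $\|h\|^2=(1-o(1))n$. But \eqref{eq:light} and (2) give $\|h|_S\|^2\le C\ell^{1-\eps+8\delta}=o(m)$, which contradicts (3).
\end{proof}

For smaller connected sets there may be exceptions, but they are few.

\begin{lemma}\label{lem:few}
There is $\beta=\beta(d)>0$ such that, for each $\delta>0$, a.a.s.\ the following holds for every normalized eigenvector $f$ of $\lambda_2,\dots,\lambda_n$ and every $s\le\ell^{1-\delta}$. At most $ne^{-3s}$ connected sets $T$ of size $s$ have $\sum_{x\in\overline T}f(x)^2\le\beta s$.
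\end{lemma}

\begin{proof}
Fix a vertex $o$ of $\T$. Each connected $s$-set is the image of one of at most $(ed)^s$ subtrees $T_0\ni o$ of size $s$, and $\iota$ produces this image with probability at least $d^{-s}/n$. Fix $T_0$. For $v\in T_0$, let $\xi_v$ be the difference of the values of $f\circ\iota$ at two children of $v$. If the image of $T_0$ has small mass as in the statement, then $|\xi|^2\le2d\beta s$. For the wave, the corresponding differences are independent Gaussians of variance $\sigma^2=2(1-\varphi_2)\ge c$.

Let $g\in\R^{T_0}$ be a standard Gaussian vector, so that $\exp(-|\xi|^2/2\beta)=\E_g\exp(i\langle g,\xi\rangle/\sqrt\beta)$. The event $|g|^2>\ell^{1-\delta/2}$ has probability at most $\exp(-c\ell^{1-\delta/2})$. Outside it, expand the exponential to order $p_0$ and apply Corollary~\ref{cor:poly}(a). The remainder has mean at most $(C\ell^{1-\delta/2}/\beta p_0)^{p_0/2}+\ell^{-100p_0}\le n^{-c}$. Hence, for fixed $\beta$ and large $n$,
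\[
\Pr\nolimits_\iota\big(|\xi|^2\le2d\beta s\big)\le e^{ds}\Big((1+\sigma^2/\beta)^{-s/2}+\exp(-c\ell^{1-\delta/2})\Big)\le(C\beta)^{s/2},
\]
where the last $C$ depends only on $d$. Take $\beta$ small.
\end{proof}

\subsection{Bounding the size of a nodal domain}

Faber--Krahn inequalities for regular trees go back to Friedman \cite{Friedman} and Leydold \cite{Leydold}. The version we need involves the range of a function instead of the size of its support. Its first step is close to the reduction to spanning forests in \cite{GMMS}.

\begin{lemma}\label{lem:FK}
Let $g\ge0$ be a function on a finite simple graph of maximum degree at most $d$, with all nonzero values in $[h,H]$. Suppose that each subset $S$ of its support spans at most $(1+\beta)|S|$ edges. Then for every integer $r\ge1$,
\[
\langle g,Ag\rangle\le2\sqrt q\,(1+\beta)\Big(\cos\frac\pi{r+1}+3q^{-r/2}\frac Hh\Big)\|g\|^2 .
\]
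\end{lemma}

\begin{proof}
Restrict the graph to the support of $g$. The edge sets in which every component has at most one cycle are the independent sets of the bicircular matroid. By hypothesis, every edge set $F$ has rank at least $|F|/(1+\beta)$. So the greedy algorithm finds an independent set carrying at least a fraction $1/(1+\beta)$ of the total edge weight $\sum g(x)g(y)$. It thus suffices to prove the bound without the factor $1+\beta$ when every component has at most one cycle.

Orient each tree component away from a leaf. In the other components, orient the cycle cyclically and the remaining edges away from it. Every vertex now has at most one parent and at most $q$ children. Give each vertex $q$ slots for children, some of which may be vacant. For a vacant slot at $v_0$, let $v_1,v_2,\dots$ be the successive ancestors of $v_0$. Put $y_j=q^{-(j+1)/2}g(v_j)$, with $y_j=0$ if $v_j$ does not exist. A walk that starts at any vertex and repeatedly picks a uniform slot reaches a vacant slot almost surely. Summing over vacant slots, we get
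\[
\sum_{\rm slots}\sum_jy_j^2=\|g\|^2,\qquad2\sqrt q\sum_{\rm slots}\sum_jy_jy_{j+1}=\langle g,Ag\rangle .
\]
For each slot, $\sum_{j\ge r}y_j^2\le2q^{-r}(H/h)^2y_0^2$. So setting these terms to zero changes $\sum y_jy_{j+1}$ by at most $3q^{-r/2}(H/h)\|y\|^2$. What remains is at most $\cos(\frac\pi{r+1})\|y\|^2$, by the formula for the top eigenvalue of a path on $r$ vertices.
\end{proof}

Let $Af=\lambda f$, let $D$ be a union of strong domains of one sign, and put $g=|f|\1_D$. For $x\in D$, the eigenvalue equation reads $(Ag)(x)=\lambda g(x)+\sum_{y\sim x,\,y\notin D}|f(y)|$. Consequently, for $\lambda\ge0$,
\begin{equation}\label{eq:flux}
\langle g,Ag\rangle=\lambda\|g\|^2+\sum_{x\in D,\ y\notin D,\ x\sim y}|f(x)f(y)|,\qquad\sum_{x\in\overline D}f(x)^2\le(1+d^2)\|g\|^2 .
\end{equation}

\begin{theorem}\label{thm:small}
For every $\eps\in(0,1)$ there is $\alpha_0>0$ such that a.a.s.\ the following holds for every eigenvector $f$ with eigenvalue $\lambda\in\{\lambda_2,\dots,\lambda_n\}$. If a union $D$ of strong domains of one sign has $\alpha n$ vertices, where $0<\alpha\le\alpha_0$, then
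\[
\lambda\le2\sqrt q\,\cos\Big(\frac{(1-\eps)\pi\log q}{\log\log(1/\alpha)}\Big).
\]
\end{theorem}

\begin{proof}
We may assume that $\lambda\ge0$ and that $f$ is normalized. Let $\delta=\eps/20$ and $s=\lceil\log(1/\alpha)\rceil$, which is as large as we like. Put $g=|f|\1_D$. We claim that, possibly after replacing $D$ by one of its domains, there are $h$ and $H$ with
\begin{equation}\label{eq:range}
H/h\le s^{1/2+3\delta},\qquad\sum_{x:\ g(x)\notin[h,H]}g(x)^2\le Cs^{-\delta}\|g\|^2 .
\end{equation}

{\em Case 1: Some domain in $D$ has at most $s^{1+2\delta}$ vertices.} Replace $D$ by that domain, keeping $s$ unchanged. Take $H=\max g$ and $h=Hs^{-1/2-2\delta}$.

{\em Case 2: All domains are larger, and $s\le\ell^{1-\delta}$.} By Fact~\ref{fact}(c), $D$ contains at least $|D|/(2ds)$ disjoint connected $s$-sets. At most $\alpha^3n$ of them are exceptional in Lemma~\ref{lem:few}, which is less than half. So $\|g\|^2\ge c|D|$ by \eqref{eq:flux}. Take $h=s^{-\delta}$ and $H^2=Cs$. The values below $h$ contribute at most $s^{-2\delta}|D|$. By Corollary~\ref{cor:poly}, those above $H$ contribute at most
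\[
H^{-2s}\sum_xf(x)^{2s+2}\le2n(2s+1)!!\,H^{-2s}\le\alpha^2|D| .
\]

{\em Case 3: All domains are larger, and $s>\ell^{1-\delta}$.} Now every domain has at least $\ell$ vertices. Theorem~\ref{thm:mass} and \eqref{eq:flux}, applied to each domain, give $\|g\|^2\ge s^{-\delta}|D|$ and $\|g\|_\infty\le s^{1/2+2\delta}$. Take $h=s^{-\delta}$ and $H=s^{1/2+2\delta}$.

This proves \eqref{eq:range}. Delete the values of $g$ outside $[h,H]$. By \eqref{eq:flux}, the resulting function has Rayleigh quotient at least $\lambda-Cs^{-\delta/2}$. Apply Lemma~\ref{lem:FK} to it with $r=\lceil(1+8\delta)\log_qs\rceil$, and with $\beta=C/s$ from Fact~\ref{fact}(b). We obtain
\[
\lambda\le2\sqrt q\cos\frac\pi{r+1}+Cs^{-\delta/2}.
\]
The last term is $o(1/\log^2s)$ as $s\to\infty$, so the theorem follows when $\alpha_0$ is small.
\end{proof}

\subsection{Counting the domains}

Define $\theta_k\in[0,\pi]$ so that $2\sqrt q\cos\theta_k$ is the point of $I$ nearest to $\lambda_k$. We have
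\[
\mu_d\big([2\sqrt q\cos\theta,\infty)\big)=\frac{2dq}\pi\int_0^\theta\frac{\sin^2x\,dx}{d^2-4q\cos^2x}=\big(1+O(\theta^2)\big)\frac{2dq\,\theta^3}{3\pi(d-2)^2}.
\]
So Theorem~\ref{thm:HY}(a) gives, for $k\ge n/\ell$,
\begin{equation}\label{eq:index}
\frac{\pi\log q}{\theta_k}=\Big(1+O\big((k/n)^{2/3}\big)+o(1)\Big)\Big(\frac{\kappa_dn}k\Big)^{1/3}.
\end{equation}
In proving Theorem~\ref{thm:main} we may assume that $\eps$ is small and that $f$ is normalized.

\begin{proof}[Proof of Theorem~\ref{thm:main}(i)]
Apply \eqref{eq:index} to the largest $k$ in the range. It gives some $\eps'>0$ such that $\theta_k\le(1-2\eps')\pi\log q/\log\log n$ throughout the range. Every domain has density $\alpha\ge1/n$. So Theorem~\ref{thm:small}, applied with $\eps'$, shows that every strong domain $D$ has more than $\alpha_0n$ vertices. Since $f$ takes both signs, also $|D|\le(1-\alpha_0)n$.

At least $(d-\lambda_2)\alpha_0(1-\alpha_0)n$ edges leave $D$. By Theorem~\ref{thm:gauss}, for each fixed $\beta>0$ at most $\beta n$ vertices have $|f|\le\beta$. Taking $\beta$ small, we see that the sum over edges in \eqref{eq:flux} is at least $cn$. So $|f|\1_D$ has Rayleigh quotient at least $\lambda_k+c$. This exceeds $\lambda_2$, because $\lambda_2-\lambda_k=o(1)$.

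No edge joins two domains of the same sign. Two such domains would therefore give a two-dimensional space on which the Rayleigh quotient exceeds $\lambda_2$, which is impossible. Hence there are exactly two strong domains, and so exactly two weak ones.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(ii)]
Write $\theta=\theta_k$. By \eqref{eq:index} and monotonicity in $k$, we have $q^{\pi/\theta}\le\ell^{1-c}$ throughout the range.

We begin with the lower bounds. There is a radius $1\le r\le\pi/\theta+1$ with
\[
\varphi_r\le-cq^{-r/2}.
\]
Indeed, by \eqref{eq:phi} we can take $r=\lceil\pi/\theta\rceil$ if $\theta\le\pi/3$, $r=2$ if $\pi/3<\theta\le2\pi/3$, and $r=1$ otherwise. Fix a vertex $o$ of $\T$. Let $j=\lceil Crq^r\rceil$, and consider
\[
P=P_1-P_2,\qquad P_1=\varphi_r^{2r}f_o^{2j+2r},\qquad P_2=f_o^{2j}\sum_{\dist(o,v)=r}(f_v-\varphi_rf_o)^{2r}.
\]
If $P>0$, then $f_o\ne0$, and $f$ has the strictly opposite sign at every vertex at distance $r$ from $\iota o$. The weak domain of $\iota o$ then has at most $Cq^r$ vertices.

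In the wave, $X_v-\varphi_rX_o$ is independent of $X_o$ and has variance at most one. Also $\E X_o^{2j+2r}\ge(2j)^r\E X_o^{2j}$. So, with $X$ in place of $f$,
\[
\frac{\E P_2}{\E P_1}\le d^r\Big(\frac r{j\varphi_r^2}\Big)^r\le\frac14,\qquad\E P_1^2\le16^{j+r}(\E P_1)^2,
\]
provided that the constant in $j$ is large. Each term of $P$ and of $P_1^2$ involves only the ends of a path of length $r$, and has degree $o(p_0)$. Moreover $\E P_1\ge\varphi_r^{2r}=n^{-o(1)}$. So Corollary~\ref{cor:poly}(a) transfers both estimates to $f$, up to factors $1+o(1)$. Since $P\le P_1$, the Cauchy--Schwarz inequality gives
\[
\Pr\nolimits_\iota(P>0)\ge\frac{(\E_\iota P)^2}{\E_\iota P_1^2}\ge c\,16^{-j-r}.
\]
Dividing by the size of the domains, we conclude that there are at least $n\exp(-Crq^r)$ weak domains. This is always $n^{1-o(1)}$, and it is at least $cn$ when $k\ge\delta n$. For $k\le\delta n$ with $\delta$ small, \eqref{eq:index} turns it into the lower bound in \eqref{eq:law}.

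For the upper bound, let $\alpha_0$ be given by Theorem~\ref{thm:small} for $\eps/4$. Put $y=(\kappa_dn/k)^{1/3}\le\log\log n$ and $\alpha=\exp(-e^{(1-\eps/2)y})$. Then $\alpha n\to\infty$, and $\alpha\le\alpha_0/2$ if $\delta$ is small. Suppose that there are more than $\alpha n+2/\alpha_0$ strong domains of one sign. At least $\alpha n$ of them have at most $\alpha_0n/2$ vertices, so some union of them has density in $[\alpha,\alpha_0]$. Theorem~\ref{thm:small} then gives
\[
\frac{\pi\log q}\theta\le\frac{1-\eps/2}{1-\eps/4}\,y,
\]
which contradicts \eqref{eq:index} for small $\delta$. So there are at most $3\alpha n$ strong domains. This is below the right side of \eqref{eq:law} when $\delta$ is small.
\end{proof}

\subsection{Future directions}

Theorem~\ref{thm:main} places the transition where $q^{\pi/\theta}=(\log n)^{1+o(1)}$. The Gaussian picture suggests that it occurs where $q^{\pi/\theta}$ is of order exactly $\log n$. A first step towards this would be to remove the loss in Theorem~\ref{thm:mass}.

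\begin{question}
Are there constants $c,C>0$ such that a.a.s.\ every normalized eigenvector satisfies $\sum_{x\in\overline T}f(x)^2\ge c|T|$ for all connected $T$ with $|T|\ge C\log n$?
\end{question}

The domains we construct surround unusually large entries. We do not know whether the first ones to appear are all of this kind.

\begin{question}
Let $f$ be the first eigenvector with a third nodal domain. Is that domain close to a ball centered at a near-maximum of $|f|$?
\end{question}

\appendix
\section{An inequality on the Gaussian star}\label{app}

We prove Lemma~\ref{lem:gap}. The splitting of the gradient in the second half of the proof is a form of the one used in \cite{BS,HHW}.

Put $\rho=\lambda/d$, so that $|\rho|\le2\sqrt q/d<1$, and write $X_i=\rho X_0+\sqrt{1-\rho^2}\,Y_i$. The $Y_i$ are standard Gaussians independent of $X_0$. They sum to zero and have correlations $-1/q$. In these coordinates only the reflection $u\mapsto u^*$ depends on $\lambda$. All norms below are $L^2$ norms. If the lemma fails, there is a sequence of triples $(\lambda,k,w)$ with
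\[
\|w\|=1,\qquad\|u-u^*\|\to0,\qquad\liminf\tfrac d2\|u\|^2\ge1 .
\]
Passing to a subsequence, we may assume that $k\to\infty$ or that $k$ is constant.

\medskip\noindent{\em The case $k\to\infty$.}
Let $h_j$ be the orthonormal Hermite polynomials, and write $u=\sum_ju_jh_{k-j}(X_0)h_j(Y_1)$. The functions $e_j=h_{k-j}(X_0)\sum_ih_j(Y_i)$ are orthogonal. They satisfy $\|e_j\|^2=d(1+q(-1/q)^j)$ and $\langle w,e_j\rangle=du_j$. In particular $u_1=0$. Let $u'$ be the part of $u$ with $j\le2$. Bessel's inequality gives
\[
1\ge\|u'\|^2+\frac d{1+q^{-3}}\|u-u'\|^2 .
\]
By Wick's formula, $|\langle u',u'^*\rangle|\le Ck^2|\rho|^{k-4}\to0$. Hence
\[
2\|u'\|^2=\langle u,u'+u'^*\rangle+o(1)\le\sqrt2\,\|u\|\,\|u'\|+o(1),
\]
and so $\|u'\|^2\le\frac12\|u\|^2+o(1)$. It follows that $1\ge\frac12\big(1+\frac d{1+q^{-3}}\big)\|u\|^2-o(1)$. This is a contradiction, because $1+d/(1+q^{-3})>d$.

\medskip\noindent{\em The case of constant $k$.}
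By compactness there are $\lambda\in I$ and $w$ with $\|w\|=1$, $u=u^*$ and $\frac d2\|u\|^2\ge1$. Let $D_0$ and $D_i$ be the derivatives in the unit directions $X_0$ and $Y_i$, and put $\nabla_i=(D_0,D_i)$. In the basis $(X_0,Y_1)$, the reflection is the matrix $J$ below. Define also
\[
J=\begin{pmatrix}\rho&\sqrt{1-\rho^2}\\ \sqrt{1-\rho^2}&-\rho\end{pmatrix},\qquad
L=\begin{pmatrix}1/d&b\\ b&q/d\end{pmatrix},\qquad b=\frac{(d-2)\rho}{2d\sqrt{1-\rho^2}}.
\]
Direct computation gives $L+JLJ=\mathrm{Id}$. The matrix $L$ is positive definite if $|\lambda|<2\sqrt q$, and is a projection of rank one if $|\lambda|=2\sqrt q$. Since $\sum_{i\ge1}D_i=0$, we have $|\nabla w|^2=\sum_i\langle\nabla_iw,L\nabla_iw\rangle$. Conditioning the $i$-th term on $(X_0,Y_i)$ and using $u=u^*$, we get
\[
k=\E|\nabla w|^2\ge d\,\E\langle\nabla u,L\nabla u\rangle=\tfrac d2\,\E|\nabla u|^2=\tfrac d2\,k\|u\|^2\ge k .
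\]
So equality holds, and $L\nabla_iw$ is a function of $(X_0,Y_i)$ for each $i$.

Identify each element of a chaos with its leading homogeneous polynomial. This commutes with differentiation, and $u$ becomes the restriction of $w$ to the plane spanned by $X_0$ and $Y_1$. Note that $X_0,Y_i,Y_j$ are linearly independent for $i\ne j$, as $d\ge3$.

Suppose that $|\lambda|<2\sqrt q$. Then $D_0w$ is a function of $(X_0,Y_i)$ for every $i$, hence of $X_0$ alone. So $D_0D_iw=0$, and $D_iw=\alpha Y_i^{k-1}$ for a constant $\alpha$. Summing over $i$ gives $\alpha\sum Y_i^{k-1}=0$, which forces $\alpha=0$ since $k\ge3$. Thus $w$ and $u$ are a nonzero multiple of $X_0^k$, contradicting $u=u^*$.

Suppose that $\lambda=\pm2\sqrt q$. Then $L$ projects onto $Z_i=(X_0\pm\sqrt q\,Y_i)/\sqrt d$. The $Z_i$ are orthonormal coordinates, and $X_0=\sum Z_i/\sqrt d$. The derivative $\partial_iw$ in the direction $Z_i$ depends only on $(X_0,Z_i)$. So for $i\ne j$ the mixed derivative $\partial_i\partial_jw$ depends only on $X_0$. By symmetry, $w=\alpha(\sum Z_i)^k+\beta\sum Z_i^k$. With $Z=Z_1$ and $Z'=\sum_{i\ge2}Z_i/\sqrt q$, this gives
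\[
u=\alpha\big(Z+\sqrt q\,Z'\big)^k+\beta\big(Z^k+q^{1-k/2}Z'^k\big).
\]
As $JLJ=\mathrm{Id}-L$, the reflection exchanges $Z$ and $Z'$ up to sign. Comparing the coefficients of $Z^{k-1}Z'$ and $ZZ'^{k-1}$ gives $\alpha=0$, since $k\ge3$. Comparing those of $Z^k$ and $Z'^k$ then gives $\beta=0$. So $w=0$, a contradiction. \qed

\end{document}
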